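\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mC}{\mathbb C}
\newcommand{\bA}{\mathbf A}
\newcommand{\mcO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fj}{\mathfrak j}
\newcommand{\br}{\underline r}
\newcommand{\me}{\widetilde\alpha}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[Rank and rational singularities]{Subquadratic rank bounds for rational singularities}
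\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $c$ complex polynomials of degree $\le d$ define a complete intersection with rational singularities if their Schmidt rank exceeds $100\,cd^{3/2}$, or if their border rank exceeds $6\,cd\log_2(4d)$. The second bound is optimal up to a constant multiple of $\log d$. Both follow from a theorem on homogeneous ideals with small log canonical threshold.
\end{abstract}
\maketitle

\section{Introduction}

Kazhdan and Ziegler proved that a collection of complex polynomials of sufficiently high rank defines a variety with rational singularities \cite[Theorem 9.3]{KZ}. They use exponential sums modulo prime powers and state no explicit bound. Later results give a bound which is quadratic in the degree. Here we lower the exponent to $3/2$, and for the border rank we obtain the optimal exponent $1$. Sections \ref{tool}--\ref{exact} prove a theorem about ideals (Theorem \ref{ideals}). The last two sections apply it to the fibers of polynomial maps.

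\subsection{Basic definitions}
Polynomials are elements of $\mC[x]=\mC[x_1,\dots,x_n]$, and a \emph{form} is a homogeneous polynomial. We fix $d\ge2$.

\begin{definition}[Rank and border rank]\leavevmode
\begin{enumerate}
\item The \emph{rank} $r(F)$ of a form $F$ of degree $\geq 2$ is the least $r$ such that $F=\sum_{i=1}^rQ_iR_i$ with forms $Q_i,R_i$ of positive degrees.
\item The \emph{border rank} $\br(F)$ is the least $r$ such that $F$ lies in the Zariski closure of the set of forms of the same degree and of rank $\le r$.
\item Both ranks are $\infty$ for nonzero linear forms and $0$ for constants. The ranks of a polynomial are those of its top-degree form.
\item For $\bar P=(P_1,\dots,P_c)$ and $\bar y\in\mC^c$ put $P_{\bar y}=\sum y_iP_i$. We set $r(\bar P)=\min_{\bar y\ne0}r(P_{\bar y})$ and $\br(\bar P)=\min_{\bar y\ne0}\br(P_{\bar y})$.
\end{enumerate}
\end{definition}

The rank goes back to Schmidt \cite{S} and is also called strength. In \cite{KZ} the factors $Q_i,R_i$ may be inhomogeneous. The rank used there is at most $r(P)+1$, so a lower bound for it gives a lower bound for $r(P)$. We always have $\br\le r$, and the inequality can be strict \cite{BBOV}. See \cite{BDLZ} for more on the border rank.

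We write $\lct(\fa)$ for the log canonical threshold of an ideal $\fa$ (see \cite{M2}). We write $\me(X)$ for the minimal exponent of a complete intersection $X\subset\bA^n$ (see \cite{CDMO}). Let $\fj(P)$ be the ideal generated by the partial derivatives of $P$.

\begin{definition}
For a nonconstant polynomial $P$ with top-degree form $F$ we put $\lambda(P)=\lct(\fj(F))$, which is $\infty$ if $F$ is linear. For a constant $P$ we put $\lambda(P)=0$. Finally, $\lambda(\bar P)=\inf_{\bar y\neq0}\lambda(P_{\bar y})$.
\end{definition}

\subsection{The basic question}

\begin{question}\label{q}
How large, in terms of $c$ and $d$, must the rank of $c$ polynomials of degree $\le d$ be to force rational singularities?
\end{question}

The best previous answer that we know combines two results. For a form $F$ of degree $d$, Kazhdan, Lampert and Polishchuk \cite[Theorem 1.4]{KLP} bound $r(F)$ by $d-1$ times the codimension of the singular locus. De Fernex, Ein and Musta\c t\u a \cite[Theorem 3.4]{dFEM} bound this codimension by $(d-1)\lambda(F)$. So $r(F)\le(d-1)^2\lambda(F)$. As in Section \ref{rat}, it follows that a rank of order $cd^2$ suffices. The same route gives the order $cd^2$ for the border rank.

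In the other direction, general forms in $cd$ variables show that at least the order $cd$ is needed, for either rank (Example \ref{ex}).

\subsection{Main results}

\begin{theorem}[Rational singularities]\label{main}
Let $\bar P=(P_1,\dots,P_c)$ be complex polynomials of degree $\le d$. Suppose that
\[
r(\bar P)>100\,c\,d^{3/2}\qquad\text{or}\qquad \br(\bar P)>6\,c\,d\log_2(4d).
\]
Then $\bar P:\bA^n\to\bA^c$ is flat. Each fiber $X$ is a nonempty, reduced, irreducible, normal complete intersection with rational singularities. Moreover,
\begin{equation}\label{mainineq}
\me(X)\ \ge\ \max\left\{\frac{r(\bar P)}{100\,d^{3/2}},\ \frac{\br(\bar P)}{6\,d\log_2(4d)}\right\}.
\end{equation}
\end{theorem}

We derive this from the following statement.

\begin{theorem}[Ideals]\label{ideals}
Let $\fa\subset\mC[x]$ be a nonzero ideal generated by forms of degree $e\ge1$, and let $\lambda=\lct(\fa)$.
\begin{enumerate}
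\item The ideal $\fa$ is contained in an ideal generated by at most $50\,\lambda e^{3/2}$ forms of positive degree.
\item There are a field $\Omega\supset\mC$ and an ideal $I\subset\Omega((t))[x]$, generated by at most $3\lambda e\log_2(4e)$ forms of positive degree, such that $\fa_e\subset I+t\,\Omega[[t]][x]_e$.
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item For the border rank, Theorem \ref{main} answers Question \ref{q} up to a factor $O(\log d)$. For the rank it leaves a gap between $cd$ and $cd^{3/2}$. We have not been able to decide whether an absolute constant times $cd$ suffices in either case.
\item The constants are not optimized. The bound for the rank is smaller than the quadratic one only for large $d$.
\item By \cite[Theorem 1.1]{CDM}, $X$ has $k$-rational singularities if and only if $\me(X)>c+k$. So replacing $c$ by $c+k$ in the two bounds gives $k$-rational singularities.
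\end{enumerate}
\end{remark}

Our starting point is the method of \cite[Lemma 2.4]{KLP}. A form of degree $e$ is the degree $e$ part of its Taylor series at any point. If it vanishes on a subvariety, it therefore lies in the ideal generated by the Taylor components of local equations at a smooth point.

Weights make this more efficient. Suppose that $\lambda$ is computed by a valuation which is monomial in local coordinates $u_i$. Normalize the weights $\omega_i$ so that $\fa$ has value $1$ and $\sum\omega_i=\lambda$. Modulo the components of $u_i$ of degree $\le e\omega_i$, all elements of $\fa$ have order $>e$. So $\lambda e$ forms suffice in this case.

The work lies in treating an arbitrary valuation. We expand along its generic arc, using the description of the threshold by arcs \cite{M1,ELM} and the dilatations of N\'eron's smoothening process \cite[Chapter 3]{BLR}. This gives part (2) of Theorem \ref{ideals}. The same estimate produces a second arc, whose order of contact with $\fa$ is only about $\sqrt e$. Along that arc we can afford to use single coefficients of powers of $t$ as generators, and this gives part (1).

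\section{The main tool}\label{tool}

In this section $\Omega\supset\mC$ is an algebraically closed field and $\mcO=\Omega[[t]]$. An \emph{arc} is a vector $\gamma=\sum_k\gamma_kt^k\in\mcO^n$. For an ideal $\fa$ we put $\ord_\gamma\fa=\min_{q\in\fa}\ord_tq(\gamma)$.

\begin{definition}
The \emph{profile} of $\gamma$ is the sequence
\[
b_k(\gamma)=n-\trdeg\big(\mC(\gamma_0,\dots,\gamma_k)/\mC(\gamma_0,\dots,\gamma_{k-1})\big),\qquad k\ge0.
\]
\end{definition}

A $\mC$-derivation $D$ of $\Omega$ acts on $\mcO$ coefficientwise. Since the characteristic is zero,
\begin{equation}\label{der}
n-b_k(\gamma)=\dim_\Omega\{D\gamma_k\ :\ D\gamma_0=\dots=D\gamma_{k-1}=0\}.
\end{equation}

Let $\xi=(\xi_1,\dots,\xi_n)$ be variables. Suppose that $y$ is a tuple of elements of $\Omega((t))[[\xi]]$ without constant term, that is, vanishing at $\xi=0$. We write $\mcO[[y]]$ for the ring of all series obtained by substituting $y$ into power series over $\mcO$.

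\begin{proposition}\label{tower}
For every arc $\gamma$ there are integers $a_0\ge a_1\ge\dots\ge0$ and rings $\mcO[[\xi]]=R_0\subset R_1\subset\dots\subset\Omega((t))[[\xi]]$ with the following properties.
\begin{enumerate}
\item There are tuples $z^k,w^k$ of lengths $a_k,n-a_k$, without constant term and with linearly independent linear parts, such that
\[
R_k=\mcO[[z^k,w^k]],\qquad R_{k+1}=\mcO[[z^k/t,w^k]].
\]
\item The tuple $w^k$ is a part of $w^{k+1}$.
\item If $q\in\mC[x]$ and $\ord_tq(\gamma)\ge k$, then $q(\gamma+\xi)\in t^kR_k$.
\item $a_k\le b_k(\gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct affine complex varieties $X_k$ over $X_0=\Spec\mC[x,t]$. They will be smooth over the $t$-line, and $X_k\to X_0$ will be an open immersion over $t\ne0$. The map $(\gamma,t):\Spec\mcO\to X_0$ will lift to $X_k$.

Given $X_k$, let $C_k$ be the closure of the image of the closed point of $\Spec\mcO$. Let $a_k$ be its codimension in the fiber $t=0$. Shrink $X_k$ around the generic point of $C_k$. We can then choose tuples $Z^k,W^k$ of regular functions such that $(t,Z^k)$ generates the ideal of $C_k$ and $(Z^k,W^k,t):X_k\to\bA^{n+1}$ is \'etale. For $W^k$ we may take any functions restricting to a transcendence basis of $\mC(C_k)$. For $k\geq1$ the map $C_k\to C_{k-1}$ is dominant, so we may require $W^k$ to extend $W^{k-1}$. In particular $a_k\le a_{k-1}$.

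Put $X_{k+1}=\Spec\mC[X_k][Z^k/t]$. It is the base change of $X_k\to\bA^{n+1}$ under $(Z,W,t)\mapsto(tZ,W,t)$. So $(Z^k/t,W^k,t)$ is \'etale on $X_{k+1}$. The arc lifts to $X_{k+1}$ because the entries of $Z^k(\gamma)$ lie in $t\mcO$.

A function $f\in\mC[X_k]$ is a rational function of $(x,t)$ with a Taylor expansion $f(\gamma+\xi)\in\Omega((t))[[\xi]]$. Let $R_k$ be the completion of $\mC[X_k]\otimes_{\mC[t]}\mcO$ along the section given by the arc, embedded in $\Omega((t))[[\xi]]$ by this expansion. Put
\[
z^k=Z^k(\gamma+\xi)-Z^k(\gamma),\qquad w^k=W^k(\gamma+\xi)-W^k(\gamma).
\]
Then (1) follows from \'etaleness, and (2) holds by construction.

For (3), suppose that $q=t^kq'$ with $q'\in\mC[X_k]$ and that $\ord_tq(\gamma)>k$. Then $q'$ vanishes at the generic point of $C_k$. Hence $q'\in(t,Z^k)\subset t\,\mC[X_{k+1}]$, and (3) follows by induction.

It remains to prove (4). Write $dh$ for the linear part of a series $h$. Let $M_k$ be the free $\mcO$-module of linear parts of elements of $R_k$. By (1), $t^kM_k\subset M_0$. Both $(dz^{k+1},dw^{k+1})$ and $(dz^k/t,dw^k)$ are bases of $M_{k+1}$. In view of (2),
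\[
dz^{k+1}=U\,dz^k/t+U'\,dw^k,
\]
where $U,U'$ are matrices over $\mcO$ and $U$ has rank $a_{k+1}$ modulo $t$. Thus $t^{k+1}dz^{k+1}\equiv U\,t^kdz^k$ modulo $tM_0$. By induction, the $a_k$ entries of $t^kdz^k$ are linearly independent in $M_0/tM_0$.

Let $D$ be a derivation killing $\gamma_0,\dots,\gamma_{k-1}$. The chain rule gives
\[
(t^kdz^k)(t^{-k}D\gamma)=D\big(Z^k(\gamma)\big)\equiv0\pmod t.
\]
So $D\gamma_k$ is annihilated by $a_k$ independent linear forms which do not depend on $D$. Now (4) follows from \eqref{der}.
\end{proof}

Several consecutive steps can be dominated by a single one.

\begin{lemma}\label{merge}
For $k\ge0$ and $\tau\ge1$ there is a tuple $\zeta$ of $a_k$ elements of $R_k$, without constant term, such that $R_{k+\tau}\subset\mcO[[\zeta/t^\tau,w^k]]$.
\end{lemma}

\begin{proof}
Put $w=w^k$. By Proposition \ref{tower}(1),(2) we can write $R_{k+\tau}=\mcO[[y,w]]$, where $(y,w)$ is a system of formal coordinates over $\Omega((t))$. Let $\pi:\Omega((t))[[y,w]]\to\Omega((t))[[w]]$ be the substitution $y=0$. Then $\pi(R_{k+\tau})=\mcO[[w]]$. Define $\zeta=z^k-\pi(z^k)$, so that $\pi(\zeta)=0$ and $R_k=\mcO[[\zeta,w]]$.

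Put $T_j=\mcO[[\zeta/t^j,w]]$. We show that $R_{k+j}\subset T_j$ for $0\le j\le\tau$. This is clear for $j=0$. Assume it for some $j<\tau$, and let $z$ be an entry of $z^{k+j}$. Every term of $z-\pi(z)\in T_j$ contains an entry of $\zeta/t^j$, so $(z-\pi(z))/t\in T_{j+1}$. Since $z/t\in R_{k+\tau}$, we also have $\pi(z)/t=\pi(z/t)\in\mcO[[w]]$. Hence $z/t\in T_{j+1}$. The entries of $w^{k+j}$ lie in $T_j\subset T_{j+1}$. Therefore $R_{k+j+1}\subset T_{j+1}$.
\end{proof}

From now until the end of Section \ref{exact}, $\fa$, $e$ and $\lambda$ are as in Theorem \ref{ideals}.

\begin{fact}[{\cite[Theorem 3.4]{dFEM}}]\label{dfem}
The non-klt locus of the pair $(\bA^n,\fa^\lambda)$ has codimension at most $\lambda e$.
\end{fact}

The next lemma is the usual computation of the codimension of a contact locus \cite[Theorem 2.1]{ELM}, written in terms of profiles.

\begin{lemma}\label{arc}
For every $M\ge1$ there is an arc $\gamma$, over a suitable $\Omega$, such that $m=\ord_\gamma\fa$ is a positive multiple of $M$ and
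\[
b_0(\gamma)\le\lambda e,\qquad \sum_{k\ge0}b_k(\gamma)=\lambda m.
\]
\end{lemma}

\begin{proof}
Let $\mu:Y\to\bA^n$ be a log resolution of $\fa$. By Fact \ref{dfem} there is a prime divisor $E\subset Y$ computing $\lambda$ such that $\mu(E)$ has codimension $\le\lambda e$. If $\nu=\ord_E\fa$, then the Jacobian of $\mu$ vanishes along $E$ to order $\lambda\nu-1$.

Choose \'etale coordinates $y_1,\dots,y_n$ near the generic point of $E$ with $E=\{y_1=0\}$. Let $\tilde\gamma$ be an arc on $Y$ centered at the generic point of $E$, with
\[
y_1=\sum_{k\ge M}\beta_{1k}t^k,\qquad y_i=\sum_{k\ge0}\beta_{ik}t^k\quad(i\ge2).
\]
Here the $\beta_{ik}$ are algebraically independent and $\Omega$ is the algebraic closure of the field they generate over $\mC$. Put $\gamma=\mu\circ\tilde\gamma$. Then $m=M\nu$, and $b_0(\gamma)$ is the codimension of $\mu(E)$.

As $D$ runs over the $\mC$-derivations of $\Omega$, the vector $D(y(\tilde\gamma))$ runs over $t^M\mcO\oplus\mcO^{n-1}$. So $D\gamma$ runs over a submodule of $\mcO^n$ of colength $M+M(\lambda\nu-1)=\lambda m$. By \eqref{der} this colength equals $\sum b_k(\gamma)$.
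\end{proof}

\section{Approximate containment}\label{approx}

Fix an integer $p\ge0$. Take $\gamma$ from Lemma \ref{arc} with $M=2^{p+1}$ and apply Proposition \ref{tower}. Cut $[0,m]$ into the initial interval $[0,m/2^p]$ and the intervals $[m/2^i,m/2^{i-1}]$, $1\le i\le p$. We give the initial interval the number $0$. The $i$-th interval then has length $\theta_im$, where
\[
\theta_0=2^{-p},\qquad\theta_i=2^{-i}\quad(1\le i\le p).
\]
Let $h_i$ be the value of $a_k$ at its left endpoint. For $i\ge1$, monotonicity shows that $h_im/2^{i+1}$ is at most the sum of the $a_k$ over $m/2^{i+1}\le k<m/2^i$. Since $a_k\le b_k(\gamma)$, we obtain
\begin{equation}\label{budget}
h_0\le\lambda e,\qquad\sum_{i=1}^ph_i\theta_i\le2\lambda.
\end{equation}

Let $S$ be a polynomial ring over $\Omega$ in finitely many variables of positive integer weights. Let $\eta$ be an $n$-tuple of elements of $S$ without constant term. A subscript $j$ denotes the component of weight $j$.

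\begin{proposition}\label{slope}
Let $J_0,\dots,J_p\ge0$ be integers and put $\rho=\sum_{i=0}^p\theta_i/(J_i+1)$. There is a homogeneous ideal $I\subset S\otimes_\Omega\Omega((t))$ with the following properties.
\begin{enumerate}
\item It has a list of generators consisting, for each $i$, of $h_i$ elements of each of the weights $1,\dots,J_i$.
\item If $q\in\fa$ and $\rho j<1$, then $q(\gamma_0+\eta)_j\in I+t(S_j\otimes\mcO)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write the $i$-th interval as $[k,k+\tau]$, and take the tuple $\zeta$ of $h_i$ series given by Lemma \ref{merge}. The generators attached to this interval are the entries of $\zeta(\eta)_j$ for $1\le j\le J_i$.

For real $\sigma\ge0$ let $G(\sigma)$ be the set of $f\in\Omega((t))[[\xi]]$ such that
\[
f(\eta)_j\in I+t^{-\lfloor\sigma j\rfloor}(S_j\otimes\mcO)\qquad\text{for all }j\ge0.
\]
It is an $\mcO$-algebra, since $\lfloor\sigma j\rfloor+\lfloor\sigma j'\rfloor\le\lfloor\sigma(j+j')\rfloor$. If a tuple $y$ without constant term lies in $G(\sigma)$, then $\mcO[[y]]\subset G(\sigma)$, because only finitely many monomials in $y$ contribute to each weight.

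Clearly $R_0\subset G(0)$. Suppose that $R_k\subset G(\sigma)$, where $[k,k+\tau]$ is the $i$-th interval, and put $\sigma'=\sigma+\tau/(J_i+1)$. The components of $\zeta(\eta)/t^\tau$ of weight $j\le J_i$ lie in $I$. For $j>J_i$ we have $\lfloor\sigma j\rfloor+\tau\le\lfloor\sigma'j\rfloor$. So the entries of $\zeta/t^\tau$ and of $w^k$ lie in $G(\sigma')$. By Lemma \ref{merge}, $R_{k+\tau}\subset G(\sigma')$.

Going through all the intervals from left to right, we get $R_m\subset G(m\rho)$. For $q\in\fa$, Proposition \ref{tower}(3) now gives
\[
q(\gamma+\eta)_j\in I+t^{m-\lfloor m\rho j\rfloor}(S_j\otimes\mcO).
\]
The exponent is positive when $\rho j<1$. Finally, $q(\gamma+\eta)\equiv q(\gamma_0+\eta)$ modulo $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ideals}(2)]
Take $S=\Omega[x]$ and $\eta=x$. Put $p=\lceil\log_2e\rceil$ and $J_i=\lfloor(p+1)e\theta_i\rfloor$. Then $\rho<1/e$, and $q(\gamma_0+x)_e=q$ for $q\in\fa_e$. So Proposition \ref{slope} gives the required inclusion. By \eqref{budget}, the number of generators is
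\[
\sum_{i=0}^ph_iJ_i\le(p+1)e\,(2^{-p}\lambda e+2\lambda)\le3\lambda e\log_2(4e).\qedhere
\]
\end{proof}

\section{Exact containment}\label{exact}

We first show how an arc produces generators which do not involve $t$.

\begin{proposition}\label{coeff}
Let $\gamma$ be any arc with $\ord_\gamma\fa\ge m\ge1$. Let $J_0,\dots,J_{m-1}\ge0$ be integers such that
\[
\sum_{k=0}^{m-1}\frac1{J_k+1}<\frac me.
\]
Then $\fa$ is contained in an ideal of $\mC[x]$ generated by at most $\sum_{k<m}b_k(\gamma)J_k$ forms of positive degree.
\end{proposition}

\begin{proof}
We use the rings $R_k$ of Proposition \ref{tower}. For $f\in\Omega((t))[[\xi]]$ write $f=\sum_{j,l}f_{j,l}t^l$, where $f_{j,l}\in\Omega[\xi]$ is a form of degree $j$. For a proper homogeneous ideal $I\subset\Omega[\xi]$ and $\sigma\ge0$ put
\[
H(I,\sigma)=\{f\ :\ f_{j,l}\in I\text{ whenever }l<-\sigma j\}.
\]
This is an $\mcO$-algebra. It contains $\mcO[[y]]$ whenever it contains a tuple $y$ without constant term.

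Put $\sigma_k=\sum_{i<k}1/(J_i+1)$. We construct ideals $0=I_0\subset\dots\subset I_m$ with $R_k\subset H(I_k,\sigma_k)$. The case $k=0$ is clear. To pass from $I_k$ to $I_{k+1}$ we adjoin the forms
\[
z_{j,\lceil-\sigma_kj\rceil},\qquad z\text{ an entry of }z^k,\quad1\le j\le J_k.
\]
There are at most $a_kJ_k\le b_k(\gamma)J_k$ of them.

We check that $z/t\in H(I_{k+1},\sigma_{k+1})$. Let $j\geq1$ and $l<-\sigma_{k+1}j$. We have $(z/t)_{j,l}=z_{j,l+1}$.
\begin{itemize}
\item If $j>J_k$, then $l+1<-\sigma_kj$, so $z_{j,l+1}\in I_k$.
\item If $j\le J_k$, then $l+1\le\lceil-\sigma_kj\rceil$. So $z_{j,l+1}$ lies in $I_k$ or is one of the new generators.
\end{itemize}
Hence $R_{k+1}=\mcO[[z^k/t,w^k]]\subset H(I_{k+1},\sigma_{k+1})$.

Let $q\in\fa_e$. Then $q(\gamma+\xi)=t^mf$ with $f\in R_m$. Comparing the parts of degree $e$ gives $q(\xi)=f_{e,-m}$. This form lies in $I_m$, because $-m<-\sigma_me$.

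We have found the required generators over $\Omega$. Once their degrees are fixed, the existence of such generators, together with multipliers expressing a basis of $\fa_e$, is the solvability of a system of polynomial equations over $\mC$. By the Nullstellensatz the system has a complex solution.
\end{proof}

For $m=1$ and $J_0=e$ this is the argument of \cite{KLP}, and with Lemma \ref{arc} it gives $\lambda e^2$ generators. To do better we need an arc of prescribed, moderate contact order. Lemma \ref{arc} gives no upper bound for $m$, so we construct such an arc by specialization.

\begin{proposition}\label{coarse}
For every $N\ge1$ there is an arc $\gamma'$, over a suitable field, such that
\[
\ord_{\gamma'}\fa\ge N+1,\qquad b_0(\gamma')\le\lambda e,\qquad\sum_{k=1}^Nb_k(\gamma')\sqrt k\le46\,\lambda N^{3/2}.
\]
\end{proposition}

\begin{proof}
Choose $p$ with $2^p\ge2N$, and let $\gamma$ and $h_i$ be as in Section \ref{approx}. Let $S=\Omega[v_1,\dots,v_N]$, where $v_j$ is an $n$-tuple of variables of weight $j$, and put $\eta=v_1+\dots+v_N$. Then $q(\gamma_0+\eta)_j$ is the coefficient of $s^j$ in $q(\gamma_0+v_1s+\dots+v_Ns^N)$.

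Apply Proposition \ref{slope} with $J_0=0$ and $J_i=\lfloor8N2^{-2i/3}\rfloor$ for $1\le i\le p$. Since $\sum_{i\ge1}2^{-i/3}<4$,
\[
\rho\le\frac1{2N}+\frac1{8N}\sum_{i=1}^p2^{-i/3}<\frac1N.
\]
So Proposition \ref{slope}(2) holds for all $j\le N$. It still holds for these $j$ after we discard the generators of $I$ of weight $>N$. Let $g_j$ be the number of generators of weight $j$. By \eqref{budget},
\begin{equation}\label{weights}
\sum_{j=1}^Ng_j\sqrt j\le\sum_{i=1}^ph_iJ_i^{3/2}\le(8N)^{3/2}\sum_{i=1}^ph_i2^{-i}\le46\,\lambda N^{3/2}.
\end{equation}

Choose an irreducible component of the zero set of $I$ in $\bA^{nN}_{\Omega((t))}$ passing through the origin. Let $\mathcal V$ be its reduced closure in $\bA^{nN}_\mcO$. The special fiber of $\mathcal V$ contains the origin, so it is nonempty. Let $\bar v=(\bar v_1,\dots,\bar v_N)$ be the generic point of an irreducible component of that fiber. Over the algebraic closure of $\Omega(\bar v)$ define
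\[
\gamma'=\gamma_0+\bar v_1t+\dots+\bar v_Nt^N.
\]
For $q\in\fa$ and $j\le N$, the polynomial $q(\gamma_0+\eta)_j$ is congruent modulo $t$ to an element of $I\cap(S\otimes\mcO)$. That element vanishes on $\mathcal V$, so $q(\gamma_0+\eta)_j$ vanishes at $\bar v$. Thus $\ord_{\gamma'}\fa\ge N+1$. Also $b_0(\gamma')=b_0(\gamma)\le\lambda e$.

Fix $1\le k\le N$ and consider the projection $\mathcal V\to\bA_\mcO^{n(k-1)}$ given by $v_1,\dots,v_{k-1}$. Generators of weight $<k$ involve only these variables. By Krull's theorem, the fiber through the generic point of $\mathcal V$ therefore has dimension at least
\[
\delta_k=n(N-k+1)-\sum_{j=k}^Ng_j.
\]
By Chevalley's semicontinuity theorem \cite[13.1.3]{EGA}, the local dimension of the fiber is at least $\delta_k$ at every point of $\mathcal V$. The point $\bar v$ is a generic point of the fiber through it. Hence
\[
\trdeg\big(\Omega(\bar v_1,\dots,\bar v_N)/\Omega(\bar v_1,\dots,\bar v_{k-1})\big)\ge\delta_k.
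\]
This transcendence degree can only increase when $\Omega$ is replaced by its subfield $\mC(\gamma_0)$. We conclude that
\[
\sum_{j=k}^Nb_j(\gamma')\le\sum_{j=k}^Ng_j\qquad(1\le k\le N).
\]
Multiply this by $\sqrt k-\sqrt{k-1}$, sum over $k$, and use \eqref{weights}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ideals}(1)]
If $e\le2500$, the bound $\lambda e^2$ noted above is at most $50\lambda e^{3/2}$. Assume that $e>2500$ and put $N=\lceil\sqrt e/10\rceil$. Take $\gamma'$ from Proposition \ref{coarse}, and set
\[
m=N+1,\qquad J_0=\lfloor2e/N\rfloor,\qquad J_k=\lfloor4e\sqrt{k/N}\rfloor\quad(1\le k\le N).
\]
Then
\[
\sum_{k=0}^N\frac1{J_k+1}<\frac N{2e}+\frac{\sqrt N}{4e}\sum_{k=1}^N\frac1{\sqrt k}\le\frac Ne<\frac me.
\]
So Proposition \ref{coeff} applies. The number of generators is at most
\[
\lambda e\cdot\frac{2e}N+\frac{4e}{\sqrt N}\cdot46\lambda N^{3/2}\le20\lambda e^{3/2}+184\lambda e\Big(\frac{\sqrt e}{10}+1\Big)<50\lambda e^{3/2}.\qedhere
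\]
\end{proof}

\begin{corollary}\label{ranks}
Every collection $\bar P$ of polynomials of degree $\le d$ satisfies
\[
r(\bar P)\le50\,d^{3/2}\lambda(\bar P),\qquad\br(\bar P)\le3\,d\log_2(4d)\,\lambda(\bar P).
\]
\end{corollary}

\begin{proof}
It is enough to treat one form $F$ of degree $e+1$ with $1\le e<d$. Apply Theorem \ref{ideals} to $\fa=\fj(F)$, discarding generators of degree $>e$. Euler's identity $(e+1)F=\sum x_i\partial_iF$ and part (1) give the first inequality.

In the same way, part (2) gives $F'\in\Omega[[t]][x]_{e+1}$ such that $F+tF'$ is a sum of $s\le3\lambda(F)e\log_2(4e)$ products of forms of positive degree over $\Omega((t))$. A complex polynomial in the coefficients which vanishes on all forms of rank $\le s$ therefore vanishes at $F+tF'$. Putting $t=0$, we see that it vanishes at $F$. So $\br(F)\le s$.
\end{proof}

\section{Irreducibility of fibers}

The remaining arguments use standard properties of the log canonical threshold on a smooth variety \cite[Section 1]{M2}:
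\begin{itemize}
\item it is monotone in the ideal, and $\lct(\fb^2)=\lct(\fb)/2$;
\item it is at most the codimension of the zero locus;
\item the local threshold $\lct_x$ does not increase under restriction to a smooth subvariety through $x$, nor under specialization in a family.
\end{itemize}

\begin{lemma}\label{top}
For every nonconstant polynomial $P$ we have $\lct(\fj(P))\ge\lambda(P)$.
\end{lemma}

\begin{proof}
Let $F$ be the top-degree form of $P$, of degree $e+1$, and let $x$ be a zero of $\fj(P)$. The functions $s^e(\partial_iP)(x+v/s)$ are polynomials in $(s,v)$. For $s\ne0$ they generate an ideal whose threshold at $v=0$ is $\lct_x(\fj(P))$. For $s=0$ they generate $\fj(F)$. So $\lct_x(\fj(P))\ge\lct_0(\fj(F))\ge\lambda(P)$.
\end{proof}

\begin{proposition}\label{fibers}
If $\lambda(\bar P)>2c$, then $\bar P$ is flat. Its fibers are nonempty, reduced, irreducible, normal complete intersections of codimension $c$.
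\end{proposition}

\begin{proof}
By Lemma \ref{top}, the critical locus of each $P_{\bar y}$ with $\bar y\ne0$ has codimension $\ge2c+1$. The locus where $\bar P$ is not smooth is the union of these loci over $\bar y\in\mathbf P^{c-1}$. So it has codimension $\ge c+2$. Every component of a fiber has codimension $\le c$, and therefore meets the smooth locus of $\bar P$. Hence every nonempty fiber is a complete intersection of codimension $c$ which is regular in codimension one. It is then reduced and normal, and $\bar P$ is flat.

No nontrivial linear combination of the $P_i$ is constant. After a linear change of the $P_i$ we may thus assume that their top-degree forms $F_i$ are linearly independent. Then $P_{\bar y}$ and $F_{\bar y}$ have the same top-degree form, so $\lambda(\bar F)=\lambda(\bar P)$. By the first paragraph, the cone $\bar F^{-1}(0)$ is a normal complete intersection. It is connected, so $\mC[x]/(\bar F)$ is a domain. Since the $F_i$ form a regular sequence, this domain is the associated graded ring of $\mC[x]/(\bar P-\bar u)$ for every $\bar u\in\mC^c$. So every fiber is nonempty and irreducible.
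\end{proof}

\section{Rational singularities}\label{rat}

We use two results on minimal exponents.

\begin{fact}[\cite{CM}]\label{cm}
Let $g$ be a nonzero, noninvertible regular function on a smooth complex variety, with Jacobian ideal $\fj(g)$. Then $\me(g)\ge\lct\big((g)+\fj(g)^2\big)$.
\end{fact}

\begin{fact}[{\cite[Theorems 1.1, 1.2 and Corollary 1.7]{CDMO}}]\label{cdmo}
Let $X\subset\bA^n$ be a complete intersection of codimension $c$, defined by $f_1,\dots,f_c$.
\begin{enumerate}
\item $\me(X)$ is the minimal exponent of $\sum y_if_i$ on $\bA^n\times(\bA^c\setminus\{0\})$.
\item $X$ has rational singularities if and only if $\me(X)>c$.
\item If all the $f_i$ vanish to order $\ge d\geq 2$ at some point, then $\me(X)\le n/d$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{ranks}, either hypothesis implies $\lambda(\bar P)>2c$. So Proposition \ref{fibers} applies.

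Let $X=\bar P^{-1}(\bar u)$, and consider $g=\sum y_i(P_i-u_i)$ on $\bA^n\times(\bA^c\setminus\{0\})$. Let $\fb$ be the ideal generated by the derivatives $\partial g/\partial x_1,\dots,\partial g/\partial x_n$. Its restriction to $\bA^n\times\{\bar y\}$ is $\fj(P_{\bar y})$. The restriction property and Lemma \ref{top} give $\lct(\fb)\ge\lambda(\bar P)$. Since $\fb^2\subset(g)+\fj(g)^2$, Facts \ref{cdmo}(1) and \ref{cm} yield
\[
\me(X)=\me(g)\ge\tfrac12\lct(\fb)\ge\tfrac12\lambda(\bar P)>c.
\]
By Fact \ref{cdmo}(2), $X$ has rational singularities. Combining $\me(X)\geq\lambda(\bar P)/2$ with Corollary \ref{ranks} gives \eqref{mainineq}.
\end{proof}

We finish with the lower bound announced in the introduction.

\begin{example}\label{ex}
Let $\bar F$ consist of $c$ general forms of degree $d$ in $n>c$ variables, and let $X=\bar F^{-1}(0)$. Then $X$ is a complete intersection which is smooth outside the origin.

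Fix $\bar y\ne0$ and complete $F_{\bar y}$ to a basis of the span of the $F_i$. The critical cone of $F_{\bar y}$ meets the common zero set of the other $c-1$ basis elements only at the origin. So this cone has dimension $\le c-1$.

On the other hand, the critical cone of $\sum_{i=1}^rQ_iR_i$ contains the common zeros of all the $Q_i$ and $R_i$. It therefore has dimension $\ge n-2r$, and this is a closed condition on forms. Together with Fact \ref{cdmo}(3) we obtain
\[
r(\bar F)\ge\br(\bar F)\ge\frac{n-c+1}2,\qquad\me(X)\le\frac nd.
\]
For $n=cd$ the variety $X$ does not have rational singularities, although $\br(\bar F)>cd/4$. For larger $n$ we have $\me(X)\le4\br(\bar F)/d$. So both assertions of Theorem \ref{main} about the border rank are optimal up to a factor $O(\log d)$.
\end{example}

\end{document}
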